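\documentclass[11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\PP}{\mathfrak{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\title{A Beurling theorem for the Ces\`aro operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper gives a complete description of the invariant subspaces of the Ces\`aro operator $C$ on the Hardy space $H^2$. After a Mellin transform, each nonzero invariant subspace is determined by a sequence of zeros in a half plane, a singular measure on the boundary line, and an exponential type, which may be infinite. We determine exactly which data occur. As consequences, we show that every $C$-invariant subspace is cyclic, and we characterize the cyclic vectors of $C$ and the $C^*$-invariant subspaces that admit spectral synthesis. We also solve the M\"untz--Sz\'asz problem for complex powers of $1-z$ in the Hardy and Bergman spaces.
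\end{abstract}

\maketitle

\section{Introduction}

The \emph{Ces\`aro operator}
$$(Cf)(z):=\frac1z\int_0^z\frac{f(\xi)}{1-\xi}\,d\xi$$
replaces the Taylor coefficients of $f$ by their arithmetic means. It is bounded on the \emph{Hardy space} $H^2$ of the unit disk $\D$. Brown, Halmos, and Shields \cite{BHS} showed that its spectrum is the disk $|z-1|\leq1$ and that each interior point is an eigenvalue of the adjoint. Indeed,
\begin{equation}\label{eigen}
C^*(1-z)^\gamma=\frac{1}{1+\gamma}(1-z)^\gamma,\qquad \Re\gamma>-\tfrac12 .
\end{equation}
Our concern is the lattice of invariant subspaces of $C$. All subspaces in this paper are closed.

Kriete and Trutt \cite{KT1} used the eigenvectors \eqref{eigen} to realize $I-C$ as the shift on a space of analytic functions. In \cite{KT2} they studied the invariant subspaces of that shift which come from inner functions and from certain zero sets. Gallardo-Guti\'errez and Partington \cite{GP} recast the problem in terms of translations on a weighted $L^2$ space of the line, and found the invariant subspaces of finite codimension. With Ross \cite{GPR}, they proved that the nontrivial $C$-invariant model spaces are the spaces $(u_\alpha H^2)^\perp$, where
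$$u_\alpha(z):=\exp\Big(\alpha\,\frac{z+1}{z-1}\Big),\qquad\alpha>0 .$$
They also described the invariant subspaces contained in one of these spaces, which are all cyclic, and, by a theorem of Domar \cite{Domar}, those which contain one. The lattice is known for the real variable Ces\`aro operator on $L^2(0,1)$ \cite{AM,BGRS}. For $C$ itself the problem has remained open; see \cite[\S12]{Ross} and, for a recent account, \cite{Liang}.

In this paper we describe the whole lattice. Write $s=x+iy$ for a point of $\C^+:=\{\Re s>0\}$. The transform
\begin{equation}\label{Kdef}
(\K f)(s):=\Gamma(s+\tfrac12)\,\big\langle f,(1-z)^{\bar s-1/2}\big\rangle_{H^2}
\end{equation}
maps $H^2$ unitarily onto a space $\HH$ of analytic functions on $\C^+$. By a \emph{divisor} we mean a measure on $\overline{\C^+}$ of the form
$$D=\sum_{\lambda\in\Lambda}2(\Re\lambda)\,\delta_\lambda+\omega,\qquad\text{with}\quad\int\frac{dD(\lambda)}{(1+|\lambda|)^3}<\infty,$$
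where $\Lambda$ is a sequence in $\C^+$ (repetitions allowed) and $\omega$ is a positive singular measure on $i\R$. In \S\ref{sec:div} we attach to $D$ a canonical product $\Theta_D$ with zeros $\Lambda$ and singular measure $\omega$. It is unimodular almost everywhere on $i\R$, but in general it is not of bounded type. Every nonzero $F\in\HH$ has a divisor $D_F$, and we set
\begin{align*}
\M(D,a)&:=\HH\cap e^{as}\,\Theta_D\,H^2(\C^+),\qquad a\in\R,\\
\M(D,\infty)&:=\{F\in\HH\setminus\{0\}: D_F\geq D\}\cup\{0\}.
\end{align*}

To say which parameters occur, let
\begin{equation}\label{beta}
\beta_D(r,t):=\int\Big[\frac1{(1+|\lambda|)^2}-\frac1{(r+|\lambda-it|)^2}\Big]dD(\lambda),\qquad r>0,\ t\in\R,
\end{equation}
and $\rho_{D,A}(t):=\sup\{r>0:\beta_D(r,t)>\log r+A\}$, where $\sup\varnothing=0$. Call $D$ \emph{admissible} if
\begin{equation}\label{adm}
\int_\R\frac{\rho_{D,A}(t)}{1+t^2}\,dt<\infty\quad\text{for some }A\in\R.
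\end{equation}
A \emph{gauge} is a $1$-Lipschitz function $h\geq0$ on $\R$ with $\int h(t)(1+t^2)^{-1}dt<\infty$. A subset of $\C^+$ is \emph{short} if it lies in $\{x\leq h(y)\}$ for some gauge $h$. For admissible $D$ put
\begin{equation}\label{aD}
a_D:=\sup\{a\in\R:\Omega_a\text{ is short}\},\qquad \Omega_a:=\big\{s:|e^{as}\Theta_D(s)|>(2x/e)^x\big\}.
\end{equation}
Our main result, Theorem \ref{main}, says that \emph{the nonzero invariant subspaces of $C$ are exactly the spaces}
$$\K^{-1}\M(D,a),\qquad D\text{ \emph{admissible}},\quad-\infty<a\leq a_D,$$
\emph{that different pairs give different subspaces, and that each of these subspaces is cyclic.} The model spaces correspond to $D=0$ and finite $a$. The cyclic vectors of $C$ are found in Corollary \ref{cyclic}, and spectral synthesis for $C^*$ is settled in Corollary \ref{synth}.

One step of the proof is Theorem \ref{zeros}, which shows that \eqref{adm} characterizes the divisors of functions in $\HH$. For separated sequences of real zeros, a criterion goes back to Fuchs \cite{Fuchs} (see also \cite{Mall}). For complex zeros the question is equivalent to the M\"untz--Sz\'asz problem for the Bergman space, posed by Krantz, Peloso, and Stoppato \cite{KPS}. Peloso and Salvatori \cite{PS} obtained a necessary condition and a different sufficient one. We solve this problem in \S\ref{sec:MS}.

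Several of our tools are classical. The model in \S\ref{sec:KT} is that of Kriete and Trutt, in the form given in \cite{PS}, and \S\ref{sec:div} is the Nevanlinna--Govorov factorization \cite{Gov}. Trading growth for an outer multiplier, as we do in \S\ref{sec:zeros}, is in the spirit of Fuchs and of Beurling and Malliavin \cite{BM}. The entire functions of \S\ref{sec:entire} are built from difference quotients, as in the ordering theorem of de Branges \cite{dB}.

\section{The Kriete--Trutt transform on a half plane}\label{sec:KT}

Throughout, $c$ denotes a positive absolute constant which may change from line to line, while $O(1)$ may depend on the data at hand. We write $H^\infty$ for $H^\infty(\C^+)$ and $N^+$ for the Smirnov class, and we use the standard theory of these classes \cite{Duren,Garnett}.

By the Paley--Wiener theorem, the formula
$$f(z)=\frac1{1-z}\int_0^\infty\psi(\xi)\,u_{\xi/2}(z)\,d\xi$$
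defines a unitary map $\psi\mapsto f$ of $L^2(0,\infty)$ onto $H^2$, which takes $L^2(2\alpha,\infty)$ onto $u_\alpha H^2$. It sends $\xi^{\bar s-1/2}e^{-\xi/2}$ to $\Gamma(\bar s+\frac12)(1-z)^{\bar s-1/2}$. Hence $F=\K f$ satisfies
\begin{equation}\label{mellin}
F(s)=\int_0^\infty\psi(\xi)\,\xi^{s-1/2}e^{-\xi/2}d\xi,\qquad
\int_\R|F(x+iy)|^2\frac{dy}{2\pi}=\int_0^\infty|\psi(\xi)|^2\xi^{2x}e^{-\xi}d\xi .
\end{equation}
In particular,
\begin{equation}\label{model}
\K\big((u_\alpha H^2)^\perp\big)=(2\alpha)^sH^2(\C^+).
\end{equation}
Summing \eqref{mellin} over $x=n/2$ with weights $1/n!$, and using \eqref{eigen} and the Paley--Wiener theorem for strips, gives the following.

\begin{Proposition}[Kriete--Trutt \cite{KT1}, Peloso--Salvatori \cite{PS}]
The map $\K$ is unitary from $H^2$ onto the space $\HH$ of analytic functions $F$ on $\C^+$ that belong to the Hardy space $H^2$ of every strip $0<x<b$ and satisfy
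$$\|F\|^2=\int|F|^2d\mu:=\sum_{n\geq0}\frac1{2\pi\, n!}\int_\R|F(\tfrac n2+iy)|^2dy<\infty .$$
The reproducing kernel of $\HH$ is $\Gamma(s+\bar w)$, and $\K C\K^{-1}$ is multiplication by $1/(s+\frac12)$.
\end{Proposition}

Thus $|F(s)|\leq\|F\|\,\Gamma(2x)^{1/2}$, and $H^\infty$ acts contractively on $\HH$. Bounded pointwise convergence $\phi_n\to\phi$ in $H^\infty$ implies $\phi_nF\to\phi F$ weakly. Every $\phi\in H^\infty$ is such a limit of polynomials in $(s-\frac12)/(s+\frac12)$. So the $C$-invariant subspaces correspond under $\K$ to the subspaces of $\HH$ that are invariant under $H^\infty$. We simply call the latter \emph{invariant}.

We need the $H^\infty$ form of Beurling's theorem \cite[Ch.~II, \S7]{Garnett}. It applies here because, by the Krein--\v Smulian theorem, the ideal below is weak-$*$ closed.

\begin{Lemma}\label{ideal}
Let $J\neq\{0\}$ be an ideal of $H^\infty$ which is closed under bounded pointwise limits. If its members have no nonconstant common inner factor, then $1\in J$.
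\end{Lemma}

If $\M$ is invariant and $F\in\HH$, then the ideal $\{\phi:\phi F\in\M\}$ is closed under such limits. Therefore
\begin{equation}\label{outer}
Q\in H^\infty\text{ outer},\quad F\in\HH,\quad QF\in\M\quad\Longrightarrow\quad F\in\M .
\end{equation}
This lets us replace the norm by a pointwise bound. Put
$$W(x):=x\log(2x/e),$$
and let $\B$ be the set of analytic functions $F\not\equiv0$ on $\C^+$ with $\log|F(s)|\leq W(x)$.

\begin{Lemma}\label{B}
If $F\in\B$, then $F/(s+1)^2$ belongs to $\HH$ and has norm at most $c$. If $F\in\HH\setminus\{0\}$, then $QF\in\B$ for some outer function $Q$ with $|Q|\leq1$.
\end{Lemma}

\begin{proof}
The first statement follows from $e^{2W(n/2)}=(n/e)^n\leq n!$. For the second, take $Q$ with $|Q|=\min(1,1/|F|)$ on $i\R$. Then $QF$ lies in the Hardy space of the strip $0<x<1$ and is bounded on both edges, so it is bounded in the strip. For $x\geq1$, Stirling's formula gives $\Gamma(2x)^{1/2}\leq ce^{W(x)}$. Now multiply $Q$ by a small constant.
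\end{proof}

\section{Divisors and types}\label{sec:div}

Let $\PP$ be the set of positive Borel measures $\nu$ on $\overline{\C^+}$ with $\int(1+|\lambda|)^{-3}d\nu<\infty$. For $s\in\C^+$ define
$$k(s,\lambda):=\frac1{2\Re\lambda}\log\Big|\frac{s+\bar\lambda}{s-\lambda}\Big|\quad(\lambda\in\C^+),\qquad k(s,it):=\frac{x}{|s-it|^2}\quad(t\in\R).$$
Since $|s+\bar\lambda|^2-|s-\lambda|^2=4x\Re\lambda$, elementary bounds for the logarithm give
\begin{equation}\label{kernel}
\frac{x}{(x+|\lambda-iy|)^2}\leq\frac{x}{|s+\bar\lambda|^2}\leq k(s,\lambda)\leq\min\Big\{\frac{x}{|s-\lambda|^2},\frac1{|s-\lambda|}\Big\}.
\end{equation}
For $\nu\in\PP$ put
$$V_\nu(s):=\int\Big[\frac{x}{(1+|\lambda|)^2}-k(s,\lambda)\Big]d\nu(\lambda).$$
By \eqref{kernel} the integrand is $O(|\lambda|^{-3})$ as $\lambda\to\infty$, uniformly for bounded $s$. So $V_\nu$ is subharmonic. If the part of $\nu$ in $\C^+$ has the form $\sum2(\Re\lambda)\delta_\lambda$, then $V_\nu$ is the logarithm of the modulus of an analytic function. We define $\Theta_D$, up to a unimodular constant, by
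$$\log|\Theta_D|=V_D .$$

Define $\beta_\nu$ as in \eqref{beta}. It is continuous, it increases with $r$, and $\beta_\nu(1,0)=0$. The triangle inequality and \eqref{kernel} give
\begin{equation}\label{mono}
\beta_\nu(r,t')\leq\beta_\nu(r+|t-t'|,t),\qquad V_\nu(s)\leq x\,\beta_\nu(x,y).
\end{equation}
Also $\beta_\nu(r,0)=o(r)$ as $r\to\infty$. Hence $V_\nu$ is bounded above on bounded sets, and $V_\nu(s)\leq o(|s|^2)$.

\begin{Proposition}\label{fact}
Each $F\in\B$ has a unique representation $\log|F|=b_Fx+V_{\nu_F}$ with $b_F\in\R$ and $\nu_F\in\PP$. The measure has the form
\begin{equation}\label{nuF}
\nu_F=D_F+\frac1\pi\log\frac1{|F(it)|}\,dt,
\end{equation}
where $D_F$ is a divisor whose sequence consists of the zeros of $F$. Moreover,
\begin{equation}\label{carleman}
b_F+\beta_{\nu_F}(r,t)\leq\log r+\tfrac32\qquad(r>0,\ t\in\R).
\end{equation}
\end{Proposition}

\begin{proof}
The function $F$ is bounded on bounded sets, and $|F|\leq1$ almost everywhere on $i\R$. The canonical factorization in half disks gives a locally finite positive measure $\nu$, made up as in \eqref{nuF} of the zeros, a singular measure, and the boundary values, with the following property. For every $R$, the function $\log|F|+\int_{|\lambda|<R}k(\cdot,\lambda)\,d\nu$ extends by odd reflection in $i\R$ to a harmonic function on $|s|<R$. This property determines $\nu$, which proves uniqueness.

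Consider the Carleman means
$$m_v(r,t):=\frac2{\pi r}\int_{-\pi/2}^{\pi/2}v(it+re^{i\theta})\cos\theta\,d\theta .$$
If $v$ is odd with respect to $i\R$ and harmonic in a disk about $it$, the mean is independent of $r$. It equals $1$ for $v=x$. Expanding in Fourier series shows that it equals $\max(r,|\lambda-it|)^{-2}$ for $v=k(\cdot,\lambda)$. Since $W(x)\leq x\log x$, we have $m_{\log|F|}(r,t)\leq\log r$. Thus, for $r\geq1$,
$$0\leq\int\Big[\frac1{\max(1,|\lambda|)^2}-\frac1{\max(r,|\lambda|)^2}\Big]d\nu=m_{\log|F|}(r,0)-m_{\log|F|}(1,0)\leq\log r+O(1).$$
It follows that $\nu(|\lambda|\leq r)=O(r^2\log r)$, and so $\nu\in\PP$.

Now $v:=\log|F|-V_\nu$ extends to an odd harmonic function on $\C$, so that $v=\sum_{n\geq1}c_nr^n\sin n(\frac\pi2-\theta)$. Both $\log|F|$ and $V_\nu$ are at most $o(|s|^2)$, and their means at $t=0$ are bounded below for $r\geq1$. Hence $\int|v(re^{i\theta})|\cos\theta\,d\theta=o(r^2)$. Since $|\sin n(\frac\pi2-\theta)|\leq n\cos\theta$, we get $c_n=0$ for $n\geq2$. That is, $v=b_Fx$.

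Taking means once more gives
$$b_F+\int\Big[\frac1{(1+|\lambda|)^2}-\frac1{\max(\varrho,|\lambda-it|)^2}\Big]d\nu\leq\log\varrho\qquad(\varrho>0).$$
Integrate this against the probability measure $p$ on $(0,\infty)$ with distribution function $(\varrho/(r+\varrho))^3$. Fubini's theorem applies, because the $p$-integral of the positive part of the bracket is $O((1+|\lambda|)^{-3})$. One checks that
$$\int\frac{dp(\varrho)}{\max(\varrho,d)^{2}}=\frac1{(r+d)^{2}}\quad(d\geq0),\qquad\int\log\varrho\,dp(\varrho)=\log r+\tfrac32 .$$
This yields \eqref{carleman}.
\end{proof}

For $F\in\B$ and a divisor $D\leq D_F$, define the \emph{type of $F$ relative to $D$} by
$$\tau_D(F):=b_F+\int\frac{d(\nu_F-D)}{(1+|\lambda|)^2}\in(-\infty,\infty].$$
When the type is finite,
\begin{equation}\label{type}
\log|F/\Theta_D|=\tau_D(F)\,x-\int k(s,\lambda)\,d(\nu_F-D)(\lambda).
\end{equation}
Multiplying $F$ by an outer function $Q$ with $|Q|\leq1$ adds $\eta=\frac1\pi\log\frac1{|Q|}dt$ to $\nu_F$ and subtracts $\int(1+|\lambda|)^{-2}d\eta$ from $b_F$. It therefore changes neither $D_F$ nor $\tau_D(F)$. For nonzero $F\in\HH$ we may thus define $D_F:=D_{QF}$ and $\tau_D(F):=\tau_D(QF)$, with any $Q$ as in Lemma \ref{B}.

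\begin{Lemma}\label{closed}
Let $D$ be a divisor and $-\infty<a\leq\infty$. Then $\M(D,a)$ is a closed invariant subspace. A nonzero $F\in\HH$ belongs to it if and only if $D_F\geq D$ and $\tau_D(F)\leq a$.
\end{Lemma}

\begin{proof}
Let $a<\infty$. If $D_F\geq D$ and $\tau_D(F)\leq a$, then \eqref{type}, applied to $QF$, shows that $F/(e^{as}\Theta_D)\in N^+$. Its boundary modulus is $|F|$, so it lies in $H^2(\C^+)$ and has norm at most $c\|F\|$. Conversely, if $F/(e^{as}\Theta_D)\in H^2(\C^+)$, then its canonical factorization and the uniqueness in Proposition \ref{fact} give $D_F\geq D$ and $\tau_D(F)\leq a$. The norm bound shows that $\M(D,a)$ is closed, and invariance is clear.

For $a=\infty$, let $I_R$ be the inner function with $\log|I_R|=-\int_{|\lambda|\leq R}k(\cdot,\lambda)\,dD$. By \eqref{kernel}, $|I_R|$ is bounded below on $|s|\geq R+1$. If $D_F\geq D$, then $QF/I_R$ is bounded on bounded sets by Proposition \ref{fact}, and hence on every strip $0<x<b$. So $F/I_R$ is in the Smirnov class of every such strip. It also lies in $L^2(\mu)$, and therefore $F/I_R\in\HH$. Conversely, $F\in I_R\HH$ implies $D_F\geq D$ on $|\lambda|\leq R$. Thus $\M(D,\infty)=\bigcap_RI_R\HH$.

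By \eqref{mellin}, omitting finitely many of the lines $x=n/2$, $n\geq1$, gives an equivalent norm on $\HH$. So multiplication by $I_R$ is bounded below, and $I_R\HH$ is closed.
\end{proof}

\section{Zero sets and outer multipliers}\label{sec:zeros}

If we discard some of the zeros of a function in $\B$, or part of its boundary decay, the function may leave $\B$. This section shows that an exponential and an outer function repair the damage, with absolute bounds. For $g\geq0$ on $\R$ write
$$\|g\|_P:=\int_\R\frac{g(t)}{1+t^2}\,dt,\qquad P[g](s):=\frac1\pi\int_\R k(s,it)\,g(t)\,dt .$$
A gauge $h$ is at least $h(y)/2$ on the interval $|t-y|\leq h(y)/2$. Since $\frac1\pi\arctan\frac12>\frac17$, we obtain
\begin{equation}\label{gauge}
P[h](x+iy)\geq h(y)/7\qquad\text{whenever }x\leq h(y).
\end{equation}

We start with a weak type estimate. Estimates of this kind are known (compare \cite{Sj}, and the comparison of area with half-plane capacity in \cite{LLN}), and we include a short proof.

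\begin{Lemma}\label{area}
If $m$ is a finite positive measure on $\R$, then the area of the set $\Omega=\{s\in\C^+:\int|s-it|^{-2}dm(t)>1\}$ is at most $\pi m(\R)$.
\end{Lemma}

\begin{proof}
By weak approximation and Fatou's lemma, we may assume that $m$ is a finite sum of point masses. Then $\Omega$ is bounded, has piecewise analytic boundary, and contains a half disk about each atom. Let $\Omega':=\C^+\setminus\overline\Omega$ and $v(s):=x\int|s-it|^{-2}dm(t)$. The function $v$ is harmonic near $\overline{\Omega'}$ and equals $x$ on $\partial\Omega'$. At infinity, $v=m(\R)\,x/|s|^2+O(|s|^{-2})$, and this expansion may be differentiated. Apply Green's formulas in $\Omega'\cap\{|s|<R\}$ and let $R\to\infty$. With $n$ the outer normal of $\Omega'$, we get
$$0\leq\int_{\Omega'}|\nabla v|^2=\int_{\partial\Omega'}x\,\partial_nv=\pi m(\R)+\int_{\partial\Omega'}x\,\partial_nx=\pi m(\R)-\operatorname{area}(\Omega).\qedhere$$
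\end{proof}

Given $\kappa\in\PP$ and $j\geq0$, we use the notation
$$T:=2^j,\quad U_j:=\beta_\kappa(T,0),\quad\varepsilon_j:=U_{j+1}-U_j,\quad J_j:=\{t:T\leq1+|t|<2T\}.$$
Note that $U_0=0$ and $\varepsilon_j\geq\frac T4\int(T+|\lambda|)^{-3}d\kappa$. Consequently,
\begin{equation}\label{dyadic}
\kappa(|\lambda|\leq4T)\leq cT^2\varepsilon_j,\qquad
\int_{|\lambda|>4T}\Big[\frac1{(|\lambda|-2T)^2}-\frac1{(|\lambda|+T)^2}\Big]d\kappa\leq c\,\varepsilon_j .
\end{equation}

\begin{Lemma}\label{key}
For $\kappa\in\PP$ there is a measurable function $r_0\geq0$ on $\R$ such that, for all $j\geq0$,
$$\int_{J_j}\frac{r_0(t)}{1+t^2}\,dt\leq c\min(1,\varepsilon_j),\qquad
\beta_\kappa(r,t)\geq U_j-c\quad\text{for }t\in J_j,\ r>r_0(t).$$
\end{Lemma}

\begin{proof}
If $\varepsilon_j>1$, take $r_0=3T$ on $J_j$ and use \eqref{mono}. If $\varepsilon_j\leq1$ and $t\in J_j$, then \eqref{dyadic} gives
$$\beta_\kappa(r,t)\geq U_j-c\,\varepsilon_j-\int_{|\lambda|\leq4T}\frac{d\kappa(\lambda)}{r^2+(t-\Im\lambda)^2}.$$
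Let $r_0(t)$ be the infimum of the $r>0$ for which the last integral is at most $1$. By Lemma \ref{area} and \eqref{dyadic}, $\int_{J_j}r_0\,dt\leq cT^2\varepsilon_j$.
\end{proof}

\begin{Lemma}\label{lip}
Let $\nu\in\PP$ and $A\in\R$. Suppose that $\rho\geq0$, $\|\rho\|_P<\infty$, and $\beta_\nu(r,t)\leq\log r+A$ whenever $r>\rho(t)$. Then there is a gauge $h\leq\rho$ with
$$V_\nu-3P[h]\leq W(x)+(A+1)x\quad\text{on }\C^+.$$
\end{Lemma}

\begin{proof}
Put $h(t):=\sup\{(r-|t-t'|)^+:\beta_\nu(r,t')>\log(2r)+A\}$. If $(r,t')$ is such a pair and $r>|t-t'|$, then $\beta_\nu(2r,t)>\log(2r)+A$ by \eqref{mono}, and so $2r\leq\rho(t)$. Hence $h\leq\rho$, and $h$ is a gauge. For $r>h(t)$ we have $\beta_\nu(r,t)\leq\log(2r)+A$. By monotonicity, $\beta_\nu(r,t)\leq\log(2\max(r,h(t)))+A$ for all $r$. Now \eqref{mono} gives
$$V_\nu(s)\leq W(x)+(A+1)x+x\log^+(h(y)/x).$$
The last term vanishes if $x\geq h(y)$. Otherwise it is at most $h(y)/e\leq3P[h](s)$, by \eqref{gauge}.
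\end{proof}

\begin{Theorem}\label{mult}
Let $F\in\B$ and let $\nu$ be a measure with $0\leq\nu\leq\nu_F$.
\begin{enumerate}
\item[(a)] There is a function $\rho\geq0$ with $\|\rho\|_P\leq c$ such that $b_F+\beta_\nu(r,t)\leq\log r+c$ whenever $r>\rho(t)$.
\item[(b)] There is a gauge $h$ with $\|h\|_P\leq c$ such that $b_Fx+V_\nu-3P[h]\leq W(x)+cx$.
\end{enumerate}
\end{Theorem}

\begin{proof}
Apply Lemma \ref{key} to $\kappa=\nu_F-\nu$, and put $\rho:=e^{-U_j}r_0$ on $J_j$. Then
$$\|\rho\|_P\leq c\sum_{j\geq0}e^{-U_j}\min(1,\varepsilon_j)\leq c\sum_{j\geq0}\big(e^{-U_j}-e^{-U_{j+1}}\big)\leq c .$$
Let $t\in J_j$ and $r>\rho(t)$, and set $r':=e^{U_j}r$. Then $r'\geq r$ and $r'>r_0(t)$. So, by \eqref{carleman},
$$b_F+\beta_\nu(r,t)\leq b_F+\beta_{\nu_F}(r',t)-\beta_\kappa(r',t)\leq\log r'-U_j+c=\log r+c .$$
This is (a), and (b) follows from Lemma \ref{lip}.
\end{proof}

\begin{Theorem}\label{zeros}
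For a divisor $D$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\M(D,\infty)\neq\{0\}$.
\item[(b)] $D$ is admissible.
\item[(c)] There is a nonzero $F\in\HH$ with $D_F=D$ and $\tau_D(F)<\infty$.
\end{enumerate}
\end{Theorem}

\begin{proof}
If (a) holds, choose $F\in\B$ with $D_F\geq D$ and apply Theorem \ref{mult}(a) with $\nu=D$. This gives (b). If (b) holds, apply Lemma \ref{lip} with $\rho=\rho_{D,A}$. We find that $e^{-(A+1)s}\Theta_DQ\in\B$, where $Q$ is outer and $\log|Q|=-3P[h]$. Dividing by $(s+1)^2$ gives (c). Clearly (c) implies (a).
\end{proof}

\section{The role of entire functions}\label{sec:entire}

For an invariant subspace $\M\neq\{0\}$, let $D_\M$ be the greatest lower bound of the measures $D_F$, $F\in\M\setminus\{0\}$. It is a divisor. Given $L\in\M^\perp$ and $H\in\HH$, put
$$E_H(s):=\int\frac{H(\zeta)\overline{L(\zeta)}}{\zeta-s}\,d\mu(\zeta),\qquad s\notin\operatorname{supp}\mu .$$
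With $d(s):=\operatorname{dist}(s,\operatorname{supp}\mu)$, we have
\begin{equation}\label{cauchy}
|E_H(s)|\leq\|H\|\,\|L\|/d(s).
\end{equation}
The support of $\mu$ is the union of the lines $x=n/2$, $n\geq0$. So the area means of $\log^+(1/d)$ over all disks of radius at least $\frac12$ are uniformly bounded.

\begin{Lemma}\label{entire}
Let $\M\neq\{0\}$ be invariant and $L\in\M^\perp$. Let $G\in\HH\cap\B$ satisfy $D_G\geq D_\M$. Then the restriction of $E_G$ to $\{x<0\}$ extends to an entire function $\Phi$, and
\begin{equation}\label{Phi}
F\Phi=FE_G-GE_F\quad\text{on }\C^+\setminus\operatorname{supp}\mu,\quad\text{for all }F\in\M .
\end{equation}
If $\Phi$ is a polynomial, then $\langle G,L\rangle=0$.
\end{Lemma}

\begin{proof}
For nonzero $F\in\M$ and $s\in\C^+$, define
$$\Phi_F(s):=\int\frac{G(\zeta)-(G/F)(s)\,F(\zeta)}{\zeta-s}\,\overline{L(\zeta)}\,d\mu(\zeta).$$
The numerator vanishes at $\zeta=s$, so $\Phi_F$ is analytic wherever $G/F$ is. Off the support of $\mu$ it equals $E_G-(G/F)E_F$.

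In $E_H$, the lines other than $i\R$ contribute a function which is bounded and analytic for $x<\frac14$. The line $i\R$ contributes the Cauchy transform of an integrable function. This is in the Smirnov class of each half plane, and its nontangential limits satisfy $E_H(it+0)-E_H(it-0)=-H(it)\overline{L(it)}$ almost everywhere. For $F\in\M$ we have $E_F=0$ on $\{x<0\}$, by invariance. Therefore
\begin{equation}\label{jump}
\Phi_F(it+0)=E_G(it-0)\quad\text{almost everywhere.}
\end{equation}
By Privalov's uniqueness theorem, $\Phi:=\Phi_F$ does not depend on $F$. It is analytic on $\C^+$, since at each point some $G/F$ is analytic. This gives \eqref{Phi}.

Fix $R$ and let $\Delta:=\{0<x<\frac14,\ |y|<R\}$. We claim that $\Phi\in N^+(\Delta)$. For $F\in\M\cap\B$, define $\chi_F\in H^\infty$ by
$$\log|\chi_F|=-\int_{|\lambda|\leq2R+1}k(\cdot,\lambda)\,d(\nu_F-D_\M).$$
We have $\log|G/F|=(b_G-b_F)x+V_{\nu_G-D_\M}-V_{\nu_F-D_\M}$, and both measures here are positive. So $\chi_FG/F$ is bounded on $\Delta$. Thus $\Phi$ is of bounded type in $\Delta$, and $\chi_F$ belongs to the ideal
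$$J:=\{\phi\in H^\infty:\phi\,\Phi\in N^+(\Delta)\}.$$
We may assume $\Phi\not\equiv0$. If $\Phi_o$ is the outer factor of $\Phi$ in $\Delta$, then $\phi\in J$ exactly when $|\phi\Phi|\leq\|\phi\|_\infty|\Phi_o|$. So $J$ is closed under bounded pointwise limits. By the definition of $D_\M$, the functions $\chi_F$ have no nonconstant common inner factor. Lemma \ref{ideal} now proves the claim.

Since $G$ is bounded on $i\R$, we have $G\overline L\in L^2(i\R)$. Hence $E_G(x+i\,\cdot)$ converges in $L^2_{\rm loc}$ as $x\to0^-$. By \eqref{jump}, $\Phi\in N^+(\Delta)$ has square integrable boundary values on the left side of $\Delta$. By the local form of Smirnov's theorem, $\Phi(x+i\,\cdot)$ converges to them in $L^2_{\rm loc}(-R,R)$ as $x\to0^+$. Morera's theorem shows that $\Phi$ continues $E_G$ across $(-iR,iR)$, and $R$ is arbitrary.

Finally, $\Phi(x)\to0$ and $-x\Phi(x)\to\langle G,L\rangle$ as $x\to-\infty$. The last statement follows.
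\end{proof}

We use this lemma twice. The first application shows that a single function of infinite type forces a subspace to contain every function of finite type.

\begin{Proposition}\label{infinite}
Let $\M\neq\{0\}$ be invariant and $D=D_\M$. If some $F\in\M$ has $\tau_D(F)=\infty$, then $\M(D,a)\subseteq\M$ for all $a\in\R$.
\end{Proposition}

\begin{proof}
Let $G\in\M(D,a)\setminus\{0\}$ and $L\in\M^\perp$. By Lemma \ref{B} and \eqref{outer}, we may assume that $F,G\in\B$. Let $\Phi$ be as in Lemma \ref{entire}. It suffices to prove that $\Phi$ is constant.

Put $\kappa:=\nu_F-D$ and $b:=a-b_F$. By \eqref{type} applied to $G$, we have $\log|G/F|\leq bx-V_\kappa$. So \eqref{cauchy} and \eqref{Phi} give
\begin{equation}\label{growth}
\log^+|\Phi|\leq O(1)+\log^+(1/d)+(bx-V_\kappa)^+
\end{equation}
on $\C^+$. The same bound, without the last term, holds on $\{x<0\}$.

Use the notation of \eqref{dyadic} for $\kappa$. Since $\tau_D(F)=\infty$, we have $U_j\to\infty$. Since $\beta_D(2^j,0)\geq0$, inequality \eqref{carleman} gives $U_j\leq j\log2+O(1)$. Hence $\varepsilon_j\leq1$ for infinitely many $j$, and we consider only these. For $s\in\C^+$ with $|s|\leq T$, \eqref{kernel} and \eqref{dyadic} give
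$$V_\kappa(s)=xU_j+\int\Big[\frac{x}{(T+|\lambda|)^2}-k(s,\lambda)\Big]d\kappa\geq x(U_j-c)-\int_{|\lambda|\leq4T}\frac{d\kappa(\lambda)}{|s-\lambda|}.$$
Writing $s=T\zeta$, we obtain
$$(bx-V_\kappa(s))^+\leq T\big(g_j(\zeta)-(U_j-b-c)\Re\zeta\big)^+,\qquad g_j(\zeta):=\frac1{T^2}\int_{|\lambda|\leq4T}\frac{d\kappa(\lambda)}{|\zeta-\lambda/T|}.$$
By \eqref{dyadic} and Minkowski's inequality, the $g_j$ are bounded in $L^{3/2}(\D)$, and so they are uniformly integrable. As $U_j\to\infty$, the area integral of $(g_j-(U_j-b-c)\Re\zeta)^+$ over $\D\cap\C^+$ tends to zero.

By \eqref{growth}, the area mean of $\log^+|\Phi|$ over $|s|\leq T$ is therefore $o(T)$. By subharmonicity, $\max_{|s|\leq T/2}\log^+|\Phi|=o(T)$ along our sequence of radii. Also $\Phi$ is bounded on $\{x\leq-1\}$. Apply the two-constants theorem in the half disks $\{x>-1,\ |s+1|<T/2-1\}$, where the arc has harmonic measure $O(1/T)$ at any fixed point. It follows that $\Phi$ is bounded on $\C$, and hence constant.
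\end{proof}

The second application is an approximation theorem.

\begin{Proposition}\label{dense}
If $D$ is admissible, then $\bigcup_{a\in\R}\M(D,a)$ is dense in $\M(D,\infty)$.
\end{Proposition}

\begin{proof}
Let $\NN$ be the closure of the union. It is invariant, and $D_\NN=D$ by Lemma \ref{closed} and Theorem \ref{zeros}. By Lemma \ref{B} and \eqref{outer}, it suffices to show that each $G\in\M(D,\infty)\cap\B$ lies in $\NN$.

We first show that $e^{-\gamma s}G\in\NN$ for some $\gamma>0$. Let $\nu_n$ be the sum of $D$ and the restriction of $\nu_G-D$ to $|\lambda|\leq n$. By Theorem \ref{mult}(b), there are gauges $h_n$ with $\|h_n\|_P\leq c$ and functions $G_n\in\B$ with
$$\log|G_n|=(b_G-c)x+V_{\nu_n}-3P[h_n].$$
Here $D_{G_n}\geq D$ and $\tau_D(G_n)<\infty$. So the functions $G_n/(s+1)^2$ form a bounded sequence in $\NN$. Pass to a subsequence along which they converge weakly, the $h_n$ converge locally uniformly to a gauge $h$, and the measures $h_n(t)(1+t^2)^{-1}dt$ converge weak-$*$ on $\R\cup\{\infty\}$. Then $P[h_n]\to P[h]+\gamma'x$ for some $\gamma'\geq0$, while $V_{\nu_n}\to V_{\nu_G}$. The weak limit is thus $e^{-\gamma s}QG$, where $\gamma=c+3\gamma'$ and $Q\in H^\infty$ is outer. By \eqref{outer}, $e^{-\gamma s}G\in\NN$.

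Next we remove the factor $e^{-\gamma s}$. Let $L\in\NN^\perp$, and let $\Phi$ be the entire function of Lemma \ref{entire} for the subspace $\NN$. For $x<0$,
$$\Phi(s)=\int_0^\infty e^{ts}\langle e^{-t\zeta}G,L\rangle\,dt=\int_0^\gamma e^{ts}\langle e^{-t\zeta}G,L\rangle\,dt .$$
The last formula persists on $\C$. So $\Phi$ is bounded on $\{x\leq1\}$, and $e^{-\gamma s}\Phi\in H^\infty$.

For $F\in\NN$, \eqref{cauchy} and \eqref{Phi} give $|F\Phi|\leq2\|F\|\|G\|\|L\|\,\Gamma(2x)^{1/2}/d$ on $\C^+$. Take logarithms and average over disks of radius $\frac12$. Since $\log\Gamma(2x)$ has bounded second derivative for $x\geq\frac12$, we get
$$|F(s)\Phi(s)|\leq c\,\|F\|\|G\|\|L\|\,\Gamma(2x)^{1/2}\qquad(x\geq1).$$
Together with the boundedness of $\Phi$ on strips, this shows that $\Psi:=\Phi/(s+1)^2$ multiplies $\NN$ boundedly into $\HH$. Since $e^{-\gamma s}\Psi\in H^\infty$, it maps $\M(D,a)$ into $\M(D,a+\gamma)$. Hence $\Psi\NN\subseteq\NN$.

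A multiplier of a nonzero reproducing kernel Hilbert space of analytic functions is bounded. So $\Psi\in H^\infty$, and $\Phi(s)=O(1+|s|^2)$ on $\C$. Thus $\Phi$ is a polynomial, and $\langle G,L\rangle=0$.
\end{proof}

\section{The lattice of invariant subspaces}\label{sec:lattice}

We can now recover an invariant subspace from its divisor and its type.

\begin{Theorem}\label{class}
Let $\M\neq\{0\}$ be an invariant subspace of $\HH$. Put $D:=D_\M$ and $a:=\sup\{\tau_D(F):F\in\M\setminus\{0\}\}$. Then $D$ is admissible and $\M=\M(D,a)$.
\end{Theorem}

\begin{proof}
By Lemma \ref{closed}, $\M\subseteq\M(D,a)$, and so $D$ is admissible by Theorem \ref{zeros}.

Suppose that $a<\infty$, and let $G\in\M(D,a)\cap\B$. For $F\in\M\cap\B$, the functions $\phi_F:=F/(e^{as}\Theta_D)$ and $\phi_G:=G/(e^{as}\Theta_D)$ lie in $H^\infty$ by \eqref{type}. Moreover $\phi_FG=\phi_GF\in\M$. The inner factor of $\phi_F$ has divisor $D_F-D$ and exponential factor $e^{-(a-\tau_D(F))s}$. By the choice of $D$ and $a$, the $\phi_F$ have no nonconstant common inner factor. Lemma \ref{ideal} gives $G\in\M$. By Lemma \ref{B} and \eqref{outer}, $\M=\M(D,a)$.

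Suppose that $a=\infty$. The spaces $\M\cap\M(D,n)$, $n\geq1$, are proper closed subspaces of $\M$. By Baire's theorem, some $F\in\M$ lies in none of them, so that $\tau_D(F)=\infty$. Propositions \ref{infinite} and \ref{dense} give $\M(D,\infty)\subseteq\M$.
\end{proof}

It remains to find the range of the type. Recall $a_D$ and $\Omega_a$ from \eqref{aD}.

\begin{Proposition}\label{range}
Let $D$ be admissible. Then $a_D>-\infty$, and $\tau_D(F)\leq a_D$ for every nonzero $F\in\M(D,\infty)$. For each $a\in(-\infty,a_D]$, including $a=\infty$ if $a_D=\infty$, there is an $F\in\HH$ with $D_F=D$ and $\tau_D(F)=a$.
\end{Proposition}

\begin{proof}
\emph{Step 1: the upper bound.} Let $F\in\B$ satisfy $D_F\geq D$ and $a<\tau:=\tau_D(F)<\infty$. We show that $\Omega_a$ is short. With $\kappa:=\nu_F-D$, formula \eqref{type} gives
$$V_D+\tau x\leq W(x)+\int k(s,\lambda)\,d\kappa(\lambda).$$
Average this over the disk of radius $\eta x$ about $s$, where $\eta:=\frac12\min(1,\tau-a)$. The left side is subharmonic. As $W''(x)=1/x$, the mean of $W$ is at most $W(x)+\eta x$. The mean of $k(\cdot,\lambda)$ is at most $c\eta^{-1}x(x+|\lambda-iy|)^{-2}$. To see this, use the first upper bound in \eqref{kernel} when $|\lambda-iy|\geq3x$, and the second otherwise. Therefore
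$$V_D(s)+\tau x\leq W(x)+\eta x+c\eta^{-1}x\,q(x,y),\qquad q(r,t):=\int\frac{d\kappa(\lambda)}{(r+|\lambda-it|)^2}.$$
So $q(x,y)>\delta:=\eta^2/c$ on $\Omega_a$. Put $h(t):=\inf\{r>0:q(r,t)\leq\delta\}$. This function is finite and $1$-Lipschitz, and $x\leq h(y)$ on $\Omega_a$.

Apply Lemma \ref{key} to $N\kappa$, where $N$ is large. Since $\tau<\infty$, the numbers $U_j$ have a finite limit $U_\infty$. Hence $\|r_0\|_P<\infty$ and $\beta_{N\kappa}=U_\infty-Nq$. For $t\in J_j$ and $r>r_0(t)$ we get $Nq(r,t)\leq U_\infty-U_j+c$. With $N$ fixed and sufficiently large, this gives $h\leq r_0$ on $J_j$ for all large $j$. Thus $h$ is a gauge, and $\Omega_a$ is short.

It follows that every finite type is at most $a_D$, and $a_D>-\infty$ by Theorem \ref{zeros}. If $a_D<\infty$, then Proposition \ref{dense} gives $\M(D,\infty)=\M(D,a_D)$, so the type $\infty$ does not occur.

\emph{Step 2: types below $a_D$.} For each $a<a_D$ we find $g\geq0$ with $\|g\|_P<\infty$ and
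\begin{equation}\label{star}
V_D+ax-P[g]\leq W(x)\quad\text{on }\C^+ .
\end{equation}
By Lemma \ref{lip}, \eqref{star} holds for some pair $(a',g')$, and we may assume $a'<a$. Choose a gauge $h$ with $x\leq h(y)$ on $\Omega_a$, and put $g:=g'+7(a-a')h$. Then \eqref{star} holds on $\Omega_a$ by \eqref{gauge}, and it is trivial off $\Omega_a$. The left side of \eqref{star} is $\log|F|$ for some $F\in\B$ with $D_F=D$ and $\tau_D(F)=a$. Now divide by $(s+1)^2$.

\emph{Step 3: the type $a_D$.} Choose real numbers $a_0<a_1<\cdots$ tending to $a_D$. We claim that there are radii $0=R_0<R_1<\cdots$ tending to infinity, and functions $g_n\geq0$ with $\sum_n\|g_n\|_P<\infty$, such that
$$V_D+a_nx-P[g_n]\leq W(x)\quad\text{for }|s|\geq R_n .$$
For $n=0$ this is \eqref{star}. For $n\geq1$, take the function $g$ in \eqref{star} for $a_{n+1}$, and let $g_n$ be a tail $g\,\mathbf 1_{\{|t|>t_n\}}$ with $\|g_n\|_P\leq2^{-n}$. Since $P[g-g_n]=O(x/|s|^2)$ at infinity, it is at most $(a_{n+1}-a_n)x$ for large $|s|$. This proves the claim.

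For $n\geq1$, let $\kappa_n$ be an absolutely continuous positive measure on $i\R$ with $\int(1+|\lambda|)^{-2}d\kappa_n=a_n-a_{n-1}$. Place it so far from the origin that $\int(1+|\lambda|)^{-3}d\kappa_n\leq2^{-n}$ and $V_{\kappa_n}\leq2^{-n}$ on $|s|\leq R_n$. Note that $V_{\kappa_n}\leq(a_n-a_{n-1})x$ everywhere. Put $\kappa:=\sum_{n\geq1}\kappa_n$ and $g:=\sum_{n\geq0}g_n$. For $R_n\leq|s|<R_{n+1}$ we have $V_\kappa\leq(a_n-a_0)x+1$. Hence
$$V_D+a_0x+V_\kappa-P[g]-1\leq W(x)\quad\text{on }\C^+.$$
The left side is $\log|F|$ for some $F\in\B$ with $D_F=D$ and
$$\tau_D(F)=a_0+\sum_{n\geq1}(a_n-a_{n-1})=a_D.$$
Again divide by $(s+1)^2$.
\end{proof}

Putting these results together gives our main theorem.

\begin{Theorem}\label{main}
The map $(D,a)\mapsto\K^{-1}\M(D,a)$ is a bijection from the set of pairs with $D$ admissible and $-\infty<a\leq a_D$ onto the set of nonzero invariant subspaces of the Ces\`aro operator on $H^2$. Moreover:
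\begin{enumerate}
\item[(a)] If $f\neq0$ and $F=\K f$, then
$$\overline{\operatorname{span}}\{C^nf:n\geq0\}=\K^{-1}\M\big(D_F,\tau_{D_F}(F)\big).$$
\item[(b)] Every invariant subspace of $C$ is cyclic.
\item[(c)] For two such pairs, $\M(D,a)\subseteq\M(D',a')$ if and only if
$$D'\leq D\quad\text{and}\quad a+\int\frac{d(D-D')}{(1+|\lambda|)^2}\leq a'.$$
\end{enumerate}
\end{Theorem}

\begin{proof}
By Theorem \ref{class} and Proposition \ref{range}, every nonzero invariant subspace comes from such a pair. Conversely, given such a pair, $\M(D,a)$ is invariant and contains a function $F$ with $D_F=D$ and $\tau_D(F)=a$. So the parameters which Theorem \ref{class} assigns to $\M(D,a)$ are $D$ and $a$. This proves that the map is a bijection.

The invariant subspace generated by a nonzero $F$ contains $F$ and lies in $\M(D_F,\tau_{D_F}(F))$. Its parameters are therefore $D_F$ and $\tau_{D_F}(F)$, which gives (a). Part (b) follows from (a) and Proposition \ref{range}. For (c), take a generator $F$ of $\M(D,a)$. By Lemma \ref{closed}, it lies in $\M(D',a')$ exactly when $D'\leq D$ and $\tau_{D'}(F)\leq a'$. Finally, $\tau_{D'}(F)=a+\int(1+|\lambda|)^{-2}d(D-D')$.
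\end{proof}

Since $\Theta_0=1$, formula \eqref{model} says that $\K((u_\alpha H^2)^\perp)=\M(0,\log2\alpha)$. Also $\HH=\M(0,\infty)$. So part (a) has the following consequence.

\begin{Corollary}\label{cyclic}
A function $f\in H^2$ is a cyclic vector for $C$ if and only if $\K f$ has no zeros in $\C^+$, $\K f$ has no singular measure on $i\R$, and $f\notin(u_\alpha H^2)^\perp$ for every $\alpha>0$.
\end{Corollary}

\begin{Corollary}\label{synth}
Let $\mathcal E\neq H^2$ be a $C^*$-invariant subspace, and let $(D,a)$ be the pair belonging to $\mathcal E^\perp$. Then $\mathcal E$ is the closed span of the root vectors $(1-z)^\gamma(\log(1-z))^j$ which it contains if and only if $D$ has no singular measure and $a=a_D$.
\end{Corollary}

\begin{proof}
Let $D'$ be the part of $D$ in $\C^+$. Differentiating \eqref{Kdef} shows that these root vectors lie in $\mathcal E$ exactly when $\bar\gamma+\frac12$ is a common zero of $\K\mathcal E^\perp$ of order greater than $j$. So $\K$ maps the orthogonal complement of their span onto $\M(D',\infty)=\M(D',a_{D'})$. Now use the uniqueness of the parameters.
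\end{proof}

\section{The M\"untz--Sz\'asz problem}\label{sec:MS}

Let $A^2$ be the Bergman space of $\D$, with normalized area measure.

\begin{Theorem}\label{MS}
Let $\Lambda$ be a sequence of distinct points of $\C^+$, and put $D:=\sum_{\lambda\in\Lambda}2(\Re\lambda)\delta_\lambda$. The following are equivalent.
\begin{enumerate}
\item[(a)] $\{(1-z)^{\lambda-1/2}:\lambda\in\Lambda\}$ is not complete in $H^2$.
\item[(b)] $\{(1-z)^{\lambda-1}:\lambda\in\Lambda\}$ is not complete in $A^2$.
\item[(c)] $\{\xi^{\lambda-1/2}e^{-\xi/2}:\lambda\in\Lambda\}$ is not complete in $L^2(0,\infty)$.
\item[(d)] $\sum_{\lambda\in\Lambda}(\Re\lambda)(1+|\lambda|)^{-3}<\infty$ and $D$ satisfies \eqref{adm}.
\end{enumerate}
\end{Theorem}

\begin{proof}
By \eqref{Kdef} and \eqref{mellin}, both (a) and (c) say that some nonzero function in $\HH$ vanishes on $\{\bar\lambda:\lambda\in\Lambda\}$. The same is true of (b). Indeed, the functions $\Gamma(\bar s+1)(1-z)^{\bar s-1}$, $s\in\C^+$, span $A^2$, and their inner products are $\Gamma(s+\bar w)$ \cite{KPS,PS}. So they correspond, under a unitary map, to the reproducing kernels of $\HH$. Condition (d) is unchanged by complex conjugation, and Theorem \ref{zeros} completes the proof.
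\end{proof}

For real exponents the criterion takes a simpler form.

\begin{Corollary}\label{real}
Suppose that $\Lambda\subseteq[1,\infty)$. Then the conditions of Theorem \ref{MS} hold if and only if
$$\int_1^\infty e^{b(t)}\,\frac{dt}{t^2}<\infty,\qquad\text{where}\quad b(t):=\sum_{\lambda\in\Lambda}\frac{2t^2}{\lambda(\lambda^2+t^2)}.$$
\end{Corollary}

\begin{proof}
Observe that $b(t)=\int[\lambda^{-2}-(\lambda^2+t^2)^{-1}]\,dD$. If $D$ is an admissible divisor, then $\beta_D(r,t)\geq b(t)-O(1)$ for all $r>0$. So $\rho_{D,A}\geq e^{b-O(1)}$, and the integral converges.

Conversely, suppose that it converges. As $b$ increases on $(0,\infty)$, we get $b(t)\leq\log t+O(1)$ for $t\geq1$. Since $D([1,t])\leq2t^2b(t)$, it follows that $D$ is a divisor. For real $\lambda$,
$$k(s,\lambda)=\frac1{2\lambda}\operatorname{artanh}\frac{2x\lambda}{|s|^2+\lambda^2}\geq\frac x{|s|^2+\lambda^2},$$
so $V_D(s)\leq x\,b(|s|)$. The set $\{it:|t|>|s|\}$ has harmonic measure $\frac12$ at $s$. Therefore
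$$V_D-P[e^b]\leq x\,b(|s|)-\tfrac12e^{b(|s|)}\leq W(x),$$
and $\M(D,\infty)\neq\{0\}$.
\end{proof}

If the points of $\Lambda$ are separated, then $b(t)=2\sum_{\lambda<t}1/\lambda+O(1)$, and Corollary \ref{real} is the theorem of Fuchs \cite{Fuchs}.

\section{Some final remarks}

The previously known subspaces are easy to locate in Theorem \ref{main}. Those of finite codimension have $a=\infty$, no singular measure, and finitely many zeros. By part (c), the proper subspaces containing $(u_\alpha H^2)^\perp$ have $D=0$, and so they are model spaces. The nonzero subspaces contained in some $(u_\alpha H^2)^\perp$ are those with $a<\infty$ and $\int(1+|\lambda|)^{-2}dD<\infty$. This recovers the descriptions in \cite{GPR}, without the use of Domar's theorem. Through the unitary equivalences of \cite{KT1} and \cite{GP}, Theorem \ref{main} also lists all shift invariant subspaces of the Kriete--Trutt space and all right translation invariant subspaces of $L^2(\R,e^{-2(e^y-1)}dy)$.

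The following example shows that $a_D$ can be finite, and that the real case is a poor guide to complex zeros. Let $\nu_0:=\frac12|t|\,dt$ on $i\R$. A direct integration gives $\beta_{\nu_0}(r,0)=\log r$. Since $|\xi+t|+|\xi-t|\geq2|\xi|$, a change of variable gives $\beta_{\nu_0}(r,t)\leq\log r$ for all $t$. The divisor $D$ of the sequence
$$\Lambda=\{1\pm i\sqrt{8n}:n\geq1\}$$
is obtained from $\nu_0$ by moving mass a distance at most $3$. Hence
$$\beta_D(r,t)\leq\log(r+3)+O(1),\qquad\beta_D(r+3,0)\geq\log r-O(1).$$
The first inequality shows that $D$ is admissible. The second, together with \eqref{carleman}, bounds $b_F+\beta_{\nu_F-D}(r,0)$ for large $r$, uniformly over $F\in\B$ with $D_F\geq D$. Letting $r\to\infty$ gives $a_D<\infty$. Thus $\Lambda$ is a zero set for $\HH$, whereas $\{2,4,6,\ldots\}$ is a set of uniqueness by Corollary \ref{real}. Yet both sequences satisfy $\sum_{|\lambda|<R}\Re(1/\lambda)=\frac12\log R+O(1)$.

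Our arguments rest on the action of $H^\infty$ on the Hilbert space $\HH$. They say nothing about the Ces\`aro operator on $H^p$ for $p\neq2$.

\end{document}
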